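# Approximate Shortest Paths in Directed Grids: Fully Dynamic in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dynamic Time Warping (DTW) distance of two curves is the length of a shortest path in a weighted directed grid. Bringmann, Kisfaludi-Bak, Künnemann, Marx and Nusser reduced DTW under translation to maintaining such a length under weight changes. They asked whether approximation allows a faster data structure. For grids with $n$ vertices, no online structure with $n^{1/2-\Omega(1)}$ time per operation was known, for any approximation factor.

We give a deterministic structure that supports weight increases, weight decreases and $(1+\varepsilon)$-approximate distance queries between any two vertices in worst-case time $n^{o(1)}$. It works online and for every layered plane digraph. The known bound of this kind for undirected planar graphs relies on small planar emulators, which digraphs lack. We instead describe the distances after a batch of changes by corrections to the distances before it.

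## 1 Introduction

An alignment of two sequences is a monotone path in a grid, and measures such as DTW ask for the cheapest one. Optimizing over translations produces many grids that differ in few weights. Bringmann et al. [4] used this to approximate DTW under translation in time $\tilde O(n^{2.5}/\varepsilon^2)$ for curves with $n$ points. Their bottleneck is an exact offline data structure for planar distances. They asked whether it can be beaten when the answers are approximate, the graph is a directed grid, and only one pair of vertices is queried.

**Dynamic planar distances.** Exact distances in planar digraphs can be maintained in time $\tilde O(n^{2/3})$ per operation [10, 13]. If all weight changes are known in advance, $\tilde O(\sqrt n)$ suffices [7]. Any polynomial improvement on $\sqrt n$ yields a truly subcubic algorithm for all-pairs shortest paths [1]. (The existence of such an algorithm was recently announced; see [12].)

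For approximate distances in *undirected* planar graphs, Filtser, Goranci, Patel and Probst Gutenberg [11] improved $\tilde O(\sqrt n)$ [2] to $n^{o(1)}$, using the planar emulators of [6]. Karczmarz and Włodarczyk [12] show that planar emulators of digraphs need quadratic size, even for reachability.

Every approximate distance structure decides reachability. There, the best online bound for a fixed embedding is $\tilde O(\sqrt n)$ [8]. Better bounds are known offline: $O(n^{0.49})$ for planar digraphs [12] and $\tilde O(n^{1/3})$ for directed grids [5]. Beating $\sqrt n$ online in directed grids is stated as an open problem in [5].

### 1.1 Our results

A *layered plane digraph* has its vertices in linearly ordered columns $V_0,V_1,\dots$. Each edge leads from a column to the next, and there are no edges $(u,v),(u',v')$ between the same columns with $u<u'$ and $v>v'$. Let $n$ be the total number of vertices, edges and columns. The graph is fixed, and an update sets the weight of one edge to any value in $[1,U]\cup\{\infty\}$. We ass"ume $U\ge2$ and $\varepsilon\le1/2$, and work on the real RAM.

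**Theorem 1.** *For every integer $2\le L\le\log^{1/14}n$, there is a deterministic online data structure for layered plane digraphs that handles updates and $(1+\varepsilon)$-approximate distance queries in worst-case time*
$$T=n^{O(1/L)}\,(\log n)^{O(L^{12})}\,(\varepsilon^{-1}\log U)^{O(L^2)},$$
*after $O(nT)$ preprocessing. For $\varepsilon\ge1/\operatorname{polylog}n$ and $U\le\operatorname{poly}(n)$, the largest $L$ gives $T=2^{O(\log^{13/14}n)}$.*

Zero weights can be replaced by $\varepsilon/n$, followed by rescaling. The DTW grid becomes layered when we take its antidiagonals as columns and subdivide its diagonal edges. Node weights move to incoming edges. So Theorem 1 answers the question of [4], without the restrictions to offline updates and to one pair of vertices. Subdividing edges also extends it to any fixed upward planar drawing, with $n^{2+o(1)}$ preprocessing.

The reduction in [4, Section 3.2] makes $\tilde O(n^2/\varepsilon^2)$ updates and queries, with weights of polynomial spread. It therefore gives the following, for which the offline case would suffice.

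**Corollary 2.** *For $\varepsilon\ge1/\operatorname{polylog}n$, DTW under translation of two $n$-point curves in the Euclidean plane can be $(1+\varepsilon)$-approximated in time $n^{2+o(1)}$.*

### 1.2 Technical overview

**Correcting an old oracle.** Suppose we have a distance oracle and then $m$ weights change. In time $m^{1}n^{o(1)}$ we build a new oracle, which answers a query by a few calls to the old one. Stacking a few such oracles and rebuilding them at different rates gives Theorem 1.

**Few corrections suffice.** Within a given distance, each changed edge influences an interval of any later column. These intervals cut the column into $O(m)$ cells. On one cell, the new distance from any source is close to an old distance plus a step function with few steps. The reason is that crossing paths can exchange their parts.

**Controlling the error.** The steps are found by subtracting estimates, which multiplies their error by a constant. Doing so on each of $\log n$ levels of a binary recursion would lose a polynomial factor. We avoid this with two sweeps across the columns, in which the error inherited from the previous step is *not* amplified.

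The first sweep computes distances from a whole column. It is slow, so we run it once per range of columns, in $K$ short steps. The second sweep handles an arbitrary source in $k\ll K$ long steps, using the result of the first as a reference. If the old oracle has error $\eta$, the error on ranges of length $\ell$ satisfies
$$E(\ell)\le\tilde O\big(E(\ell/k)+k\,E(\ell/K)+kK\eta\big).$$
Since $\log k\ll\log K$, the total loss is subpolynomial.

Several ingredients are classical: the Monge property and divide and conquer along paths in grids [3], separating by short directed paths [15], and staggered rebuilding [14]. Our Lemma 6 is a weighted analogue of the description of reachable sets by an interval and a depth label in [5].

## 2 Preliminaries & notation

We view a path $P$ as a function from columns to vertices and write $\ell(P)$ for its length. The edges between two consecutive columns are totally ordered. Hence, for paths over the same columns, the pointwise minimum and maximum are paths, and
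$$\ell(P\wedge Q)+\ell(P\vee Q)=\ell(P)+\ell(Q).$$
The pointwise median of three paths is also a path, made of their edges. Two paths that swap their order share a vertex. All statements have mirror images, obtained by reversing the edges or flipping the columns, and we use these freely.

A *gate* is an interval of a column, possibly a single vertex. For a gate $A$, let $A^\uparrow$ be the vertices of its column that are at least $\min A$, and $A^\downarrow$ those that are at most $\max A$. Write $A\preceq A'$ if $\min A\le\min A'$ and $\max A\le\max A'$. Let $d(A,B)$ be the minimum length of a path from $A$ to $B$, and $d(A,J,B)$ the minimum among those that visit the gate $J$.

**Lemma 3.** *Let $V$ be a column, and let $p\le w\le q$ lie in a later column.*

*(a) For gates $T\preceq T'$ of $V$, we have $d(T,p)+d(T',q)\le d(T,q)+d(T',p)$.*

*(b) Let $P,Q$ lead from a gate $A\subseteq V$ to $p,q$, and let $R$ lead from $V$ to $w$. One of $R\vee P$ and $R\wedge Q$, determined by the start of $R$, leads from $A$ to $w$ and has length at most*
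$$\ell(R)+\max\{\ell(P)-d(V,p),\ \ell(Q)-d(V,q)\}.$$

*(c) Let gates $T^-\preceq T^+$ of $V$ both reach $p$ and $q$, and put $\psi=d(T^-,\cdot)-d(T^+,\cdot)$. For all gates $A,A'$ between $T^-$ and $T^+$,*
$$d(A,w)+d(A',p)\le d(A,p)+d(A',w)+\psi(q)-\psi(p).$$

**Estimates.** An estimate of $z$ has *error $E$* if it lies in $[z,(1+E)z]$. It has *error $E$ at scale $D$* if it is at least $z$, and at most $z+ED$ whenever $z\le D$. Taking the minimum over the $O(\log(nU))$ relevant powers of two turns the second guarantee into the first, with error $2E$.

The notation $\tilde O$ hides a fixed power of $\log n$. All error parameters will be known in advance and smaller than a suitable inverse power of $\log n$.

**Lemma 4 (probes).** *Suppose that the minimum of $\phi$ over any interval of a column can be estimated with error $E$ at scale $D$. Given an interval $I$ and $\beta\le D/2$, with $O(\log n)$ estimates we can do one of the following:*

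- *certify that $\phi>\beta$ on $I$;*
- *find $p\in I$ with $\phi(p)\le\beta+\tilde O(E)D$ such that $\phi>\beta$ on the part of $I$ below $p$.*

We call $p$ the *first $\beta$-probe* of $I$. The *last $\beta$-probe* is its mirror image. Similarly, repeatedly moving to the half with the smaller estimate finds a minimizer of $\phi$, with the error increased by a factor $O(\log n)$.

**Lemma 5.** *Suppose that interval minima of $\phi$ can be estimated with error $E$. Let $\chi$ be defined on $\{\phi\le2D\}$ and computable up to $\pm\xi$, where $\xi\le D$. Assume $|\chi|=O(D)$ and $\chi(w)\le\chi(w')+\xi$ for $w\le w'$. With $\tilde O(D/\xi)$ evaluations we can cover $\{\phi\le D\}$ by $\tilde O(D/\xi)$ disjoint intervals $[p,q]$ such that $\phi(p),\phi(q)\le2D$ and $\chi(q)-\chi(p)\le6\xi$.*

Lemmas 3–5 are proved in Appendix A.

**Lemma 6 (profiles).** *Let $A$ be a gate of column $V$. Suppose that distances between gates of $V$ and of a later column can be estimated with error $E$. We can cover the vertices $w$ of that column with $d(A,w)\le D$ by $\tilde O(1/E)$ intervals whose endpoints are within distance $2D$ of $A$. Each interval has an offset $\kappa\ge0$ such that all its vertices satisfy*
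$$d(A,w)\le d(V,w)+\kappa\le d(A,w)+O(ED).$$

*Proof.* Apply Lemma 5 to $\phi=d(A,\cdot)$ and $\chi=d(A^\downarrow,\cdot)-d(A^\uparrow,\cdot)$, which is nondecreasing by Lemma 3(a). Both $A$ and $V$ lie between $A^\downarrow$ and $A^\uparrow$. On an interval $[p,q]$, Lemma 3(c) lets us take $\kappa=d(A,p)-d(V,p)+O(ED)$. ∎

We call this list the *profile* of $A$ at scale $D$.

## 3 Maintaining approximate distances

### 3.1 Oracles

Fix integers $k,\tau,h\ge2$, and put $K=k^\tau$ and $r=k^{\tau^2}$. Pad the graph with empty columns so that the last is $V_N$, where $N=r^h\le n^2$.

For $0\le j<h$, a *block* of level $j$ is a range of columns $[ir^{j+1},(i+1)r^{j+1}]$. Its *posts* are its columns divisible by $r^j$. A *window* is the range between two posts of a block, and its *length* is the number of gaps between consecutive posts in it. A window of length 1 is a block of the next lower level, or a pair of adjacent columns.

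An *oracle with error $E$* estimates the following, for gates in any one block:

- *Plain queries* $d(A,B)$, where $A$ or $B$ lies on a post. The query is *full* if both do.
- *Through queries* $d(A,J,B)$, where $J$ lies on a post, and $A$ or $B$ is a single vertex or lies on a post.

A through query has *type 1* if $A$ and $B$ both lie on posts. It has *type 2* if just one does and the other lies in a window of length 1 adjacent to $J$. Otherwise it has *type 3*.

An oracle estimates every distance $d(s,t)$. Indeed, the smallest block containing $s$ and $t$ has a post strictly between them, unless their columns are equal or adjacent. Queries between adjacent columns are range minima in the order of the edges. We answer them exactly from a persistent search tree [9] of the weights.

A *route* is a path given by a procedure that returns its vertex in any requested column, together with a *price*, an upper bound on its length. Routes are closed under concatenation, $\wedge$ and $\vee$.

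**Lemma 7.** *Suppose that plain queries and queries of types 1 and 2 inside a window, including those of lower levels, have error $E$. Then each plain query inside it has a route of price at most $(1+\tilde O(E))\,d(A,B)$. An access takes $\tilde O(1)$ such queries.*

*Proof.* First choose the endpoints by halving. If one endpoint is not on a post, choose the vertex on the nearest post between them by halving with type 2 queries. Between two posts, choose the vertex on a middle post with type 1 queries. Recurse on both parts, passing to the lower level in windows of length 1.

The recursion has depth $O(\log n)$, and each choice loses a factor $1+O(E\log n)$. The choices are deterministic, so an access follows just one branch. ∎

The rest of this section proves the following theorem and derives Theorem 1 from it.

**Theorem 8.** *Let an oracle with error $\eta$ and query time $Q$ be given, and let $m$ weights change. Put*
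$$\Lambda=\eta^{-1}\log(nU),\qquad \Gamma=(\log n)^{O(\tau^2h)}K^{h+1},$$
*and assume that $\Gamma\eta$ is below a suitable inverse power of $\log n$. In time $m\,r^{O(1)}\Lambda^{O(h)}Q$ we can build an oracle for the new weights with error $\Gamma\eta$ and query time $\Lambda^{O(h)}Q$. The old oracle is not modified.*

From now on $d^\circ$ denotes old distances and $d$ new ones. Queries in a block without changed edges go to the old oracle. We process the other blocks bottom-up, and the windows of each block by increasing length. All errors below are taken to be at least $\eta$.

### 3.2 Cells and tables

Fix a window $[c,M]$ and a scale $\Theta$. For the head $y$ of each changed edge in the window, use Lemma 4 to find an interval of $V_M$ that contains all $w$ with $d^\circ(y,w)\le\Theta$ and whose endpoints have $d^\circ(y,\cdot)\le2\Theta$. These intervals cut $V_M$ into *cells*. The *pinch* of a cell is a rightmost head whose interval contains the cell, if there is one.

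> **(∗)** Let a path in the window end in a cell $C$ and have old or new length at most $\Theta$. If $C$ has no pinch, or the path does not start left of the pinch's column, then the path contains no changed edge.

Otherwise, the head of its last changed edge would have an interval containing $C$ and would lie right of the pinch.

Let $A$ be a gate in the window and $f=d(A,\cdot)$. A *term* for $A$ is a triple $(I,Y,\kappa)$, where $I$ is an interval inside a cell, $Y$ is $A$ or a vertex, and $\kappa\ge-O(\Theta)$. Its *value* at $w\in I$ is $d^\circ(Y,w)+\kappa$. Whenever the value is at most $\Theta$, we require a route from $A$ to $w$ whose length is at most the value. In particular, values are nonnegative.

A *table* has $\Lambda^{O(1)}$ terms per cell, and $\bar f(w)$ denotes the least value at $w$. The next lemma builds tables without increasing the relative error $E$.

**Lemma 9.** *Suppose that for each $p$ in a cell $C$ we can request a route from $A$ to $p$, of price at most $(1+E)f(p)+\zeta$ whenever this is at most $\Theta$. With $\Lambda^{O(1)}$ requests, accesses and old queries we can build a table on $C$ such that*
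$$\bar f(w)\le(1+E)f(w)+\zeta+\tilde O(\eta)\Theta$$
*whenever the right side is at most $\Theta$.*

*Proof.* Let $\xi=\tilde O(\eta)\Theta$ bound the additive error of old estimates and old routes for distances up to $6\Theta$. If $C$ has no pinch, or $A$ is not left of it, the single term $(C,A,\xi)$ works by (∗). Otherwise let $y$ be the pinch and $\phi=d^\circ(y,\cdot)$.

*Terms.* Let $p\in C$ have $\phi(p)\le5\Theta$ and a route $P$ of price $\hat f(p)\le\Theta$. Compute $\kappa_p$ with
$$\xi\le\kappa_p-(\hat f(p)-\phi(p))\le2\xi.$$
If $P$ passes at or above $y$, then $(C\cap p^\uparrow,y,\kappa_p)$ is a term. To see this, let $w\ge p$ have value at most $\Theta$, and take an old route $R$ from $y$ to $w$. Follow $P$ to the column of $y$, and then follow $P\vee R$.

By (∗), the second part of $P$ is unchanged. The path $P\wedge R$ leads from $y$ to $p$, so its old length is at least $\phi(p)$. Measuring the part after the column of $y$ in old weights, our path therefore has length at most
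$$\hat f(p)+\phi(w)+\xi-\phi(p)\le\phi(w)+\kappa_p\le\Theta.$$
By (∗) this is also its new length. If $P$ passes below $y$, we get the term $(C\cap p^\downarrow,y,\kappa_p)$ instead.

*Choosing the terms.* Try all multiples $\beta\in[0,4\Theta]$ and $\theta\in[-5\Theta,2\Theta]$ of $\eta\Theta$. Call $p$ *good* if it yields a term with $\kappa_p\le\theta$. Label a position $i\in C$ *true* if $C\cap i^\uparrow$ has no first $\beta$-probe for $\phi$, or if that probe is good and its route passes at or above $y$. Add a false position below $C$ and a true one above it. Binary search finds a false position $i$ followed by a true one. Keep the terms of their two probes, and also run the mirrored search.

*Error.* Let $w$ satisfy the condition of the lemma. By symmetry, let a shortest path from $A$ to $w$ pass at or above $y$. It meets the old path from $y$ to the top of the interval of $y$, so $\phi(w)\le3\Theta$. Take $\beta$ to be $\phi(w)$ rounded up. For every $\beta$-probe $p\ge w$, the exchange above, applied to exact shortest paths, gives
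$$f(p)\le f(w)-\phi(w)+\phi(p)\le f(w)+\tilde O(\eta)\Theta.$$
Hence $\kappa_p\le(1+E)f(w)-\phi(w)+\zeta+\tilde O(\eta)\Theta$. Take $\theta$ to be this bound rounded up. Then all $\beta$-probes $p\ge w$ are good.

If $w>i$, the probe of position $i+1$ exists and is at most $w$. It is good and passes at or above $y$, so its term covers $w$. If $w\le i$, the probe of position $i$ is at least $w$ and hence good. As $i$ is false, its route passes below $y$, so its term covers $w$. ∎

Mirrored tables describe distances $g=d(\cdot,B)$ from $V_M$ to a later gate $B$. A *common cell* is a nonempty intersection of a cell from each side.

**Lemma 10.** *Take tables $\bar f,\bar g$ on $V_M$ at scale $\Theta$, for gates $A,B$ of which one is a vertex or lies on a post. For an interval $I$ inside a common cell, $\Lambda^{O(1)}$ old queries find a route from $A$ through $I$ to $B$ of price at most*
$$\min_I(\bar f+\bar g)+\tilde O(\eta)\Theta,$$
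*provided this is at most $\Theta$. After doing so once for each common cell, we can handle arbitrary intervals. The same holds for $\min_I\bar f$.*

*Proof.* For each pair of terms $(I_1,Y,\kappa)$ and $(I_2,Z,\kappa')$, find an approximate minimizer for the old through query $d^\circ(Y,I\cap I_1\cap I_2,Z)$. If its estimate plus $\kappa+\kappa'$ is at most $\Theta$, then so are both values, and we concatenate their routes. An arbitrary interval consists of at most two partial common cells and a run of whole ones. A range minimum structure handles the run. ∎

### 3.3 Reduction to full queries

The *potentials* of a window $[c,c']$ are $b=d(V_c,\cdot)$ on $V_{c'}$ and $a=d(\cdot,V_{c'})$ on $V_c$. Its *core data* with error $E$ consist of two parts:

- for every scale $\Theta$, a table with $\bar b\le b+E\Theta$ wherever $b\le\Theta/2$, and likewise for $a$;
- a structure that answers full queries between $V_c$ and $V_{c'}$ with error $E$.

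By Lemma 10, the tables also give interval minima of $a$ and $b$ with error $\tilde O(E)$.

**Lemma 11.** *Suppose that the core data of all windows inside $W$, and all queries of lower-level blocks inside $W$, have error $E$. Then all queries inside $W$ can be answered with error $\tilde O(E)$. Type 1 queries need only the core data of shorter windows.*

*Proof.* Consider a query $d(A,J,B)$ with $J\subseteq V_M$. If $A$ or $B$ lies in $V_M$, it is a plain query. Otherwise let $[c,c']$ be the smallest window containing it. Fix a scale $D$ and put $\Theta=32D$. Cells are the common cells of $[c,M]$ and $[M,c']$.

*Type 1.* Compute the profiles of $A$ and $B$ on $V_M$. For each pair $I,I'$ of their intervals, estimate $d(V_c,J\cap I\cap I',V_{c'})$ by Lemma 10 and add both offsets. Return the minimum.

*Types 2 and 3.* By symmetry, either $B\subseteq V_{c'}$, or $B$ is a vertex and neither gate lies on a post. Let $x$ be the column of $A$. We use plain queries and routes inside $[c,M]$ and $[M,c']$. We check at the end that these have error $\tilde O(E)$. Below, $Z$ is either $V_{c'}$ or a vertex right of $V_M$.

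*Step 1: one cell.* For $I$ inside a cell, we estimate $d(V_x,I,Z)$ with error $\tilde O(E)$ at scale $8D$. Build tables for $V_x$ and $Z$ on this cell by Lemma 9, using the stored table if $Z=V_{c'}$. Then apply Lemma 10.

*Step 2: many cells.* A *range structure* for $Z$ and a run of cells gives the same estimate for every interval $I$ in the run and every $x$. For each cell $C$ and each multiple $\theta\le8D$ of $\eta D$, binary search with Step 1 finds a column $x_\theta(C)$ whose estimate is at most $\theta$, while that of the previous column is not. We allow the boundary answers $c$ and $\infty$.

Since $d(V_x,C,Z)$ is nonincreasing in $x$,
$$d(V_x,C,Z)\le\theta-\tilde O(E)D\ \Longrightarrow\ x_\theta(C)\le x\ \Longrightarrow\ d(V_x,C,Z)\le\theta.$$
So range minima of $x_\theta$ handle the whole cells in $I$. Step 1 handles the partial ones.

*Step 3: replacing $B$.* We find $\Lambda^{O(1)}$ triples $(I,Z,\kappa)$ with $d(\cdot,B)\le d(\cdot,Z)+\kappa$ on $I$. Every $w$ with $d(w,B)\le D$ will be covered by a triple for which this is tight up to $\tilde O(E)D$ and $d(w,Z)\le3D$. Each $I$ will lie in one cell or in a run with a stored range structure for $Z$.

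If $B\subseteq V_{c'}$, use the profile of $B$ and one range structure for $V_{c'}$. Now let $B$ be a vertex $t$.

For each cell, binary search gives a *hub*: a route from the cell, of length at most $2D$, that reaches at least as far right as any path of length at most $D$ from the cell. By Lemma 7, it is within $\tilde O(E)D$ of the distance between its endpoints. Its last column is its *depth*.

Group the cells into dyadic runs, called *bars*. The hub of a bar is a deepest hub of its cells. Two bars of the same size are *neighbors* if at most two bars of that size between them are as deep as the shallower of the two. A bar has at most six neighbors that are at least as deep as itself, so the number of neighboring pairs of each size is linear in the number of bars. For each ordered pair of neighbors, store a range structure for the first bar and the endpoint of the second bar's hub.

Call a bar *live* if its hub reaches the column of $t$, and *low* if it does so at or below $t$. Bars that are not live contain no $w$ with $d(w,t)\le D$.

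Descend the hierarchy, keeping at most two bars that are consecutive among the live bars of their size. They have at most four live children, which are pairwise neighbors. Keep the last low child and its live successor, or the first live child if none is low. Each discarded live child then has a kept neighbor of one of two kinds:

- the neighbor is below it and has a hub passing above $t$;
- the neighbor is above it and is low.

Consider the first case, the other being its mirror image. Let $H$ be that hub and $Z$ its endpoint. Every path from the discarded bar to $t$ meets $H$, so $d(w,Z)\le d(w,t)+2D$ on this bar.

Take $w\le w'$ in the bar and a shortest path $R$ from $w$ to $Z$. The path $R\vee H$ is longer than $R$ by at most $\tilde O(E)D$, and it passes above $t$. It thus meets every path from $w'$ to $t$. Exchanging their ends gives
$$d(w,t)+d(w',Z)\le d(w,Z)+d(w',t)+\tilde O(E)D.$$
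So Lemma 5 applies to $\phi=d(\cdot,t)$ and $\chi=d(\cdot,t)-d(\cdot,Z)$. Each resulting interval $[p,q]$ gives a triple with $\kappa=\chi(q)+\tilde O(E)D$. Finally, each cell $C$ kept at the bottom gives the triple $(C,t,0)$.

*Step 4: the answer.* For each triple $(I,Z,\kappa)$ and each interval $I'$ in the profile of $A$, estimate $d(V_x,J\cap I\cap I',Z)$ and add both offsets. Every such sum is an upper bound. If $d(A,J,B)\le D$, the pair containing the vertex of an optimal path gives error $\tilde O(E)$ at scale $D$.

*Dependencies.* A plain query is a full query, a lower-level query, or a type 2 query with $J$ a whole post. Type 1 uses only core data. Type 2, including its precomputation, uses only core data and lower-level blocks. Routes use these queries, and type 3 uses plain queries and routes. This chain has constant length, so all errors are $\tilde O(E)$. ∎

### 3.4 Two sweeps

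We now compute accurate values for a window from shorter windows. Both sweeps use the following step, in which the short window's error is charged only to the part of the path inside it.

**Lemma 12.** *Let $c<M<c'$ be posts, and let all queries inside $[M,c']$ have error $E$. Let $\bar b$ be a table for $V_c$ on $V_M$ at scale $\Theta$. There is $\rho=\tilde O(E)$ such that, after preprocessing, we can find for any interval $I\subseteq V_M$ and gate $B\subseteq V_{c'}$ a route from $V_c$ through $I$ to $B$. Its price is at most*
$$\bar b(w)+(1+\rho)\,d(w,B)+\tilde O(\eta)\Theta$$
*for every $w\in I$ for which this is at most $\Theta$.*

*Proof.* Let $a=d(\cdot,V_{c'})$. By Lemmas 7 and 9, build a table with $\bar a\le(1+\tilde O(E))a+\tilde O(\eta)\Theta$ wherever this is at most $\Theta$. Prepare Lemma 10 for $\bar b$ and $\bar a$.

Given $B$, compute its profile on $V_M$ at every scale $D$. For a profile interval $[p,q]$ with offset $\kappa$, apply Lemma 10 to $I\cap[p,q]$. This gives a route to $V_{c'}$. Redirect its second part into $B$ by Lemma 3(b), using routes from $p$ and $q$ to $B$. The price rises by at most $\kappa+\tilde O(E)D$.

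Return the cheapest result. For the bound, take the scale with $D/2<d(w,B)\le D$ and the profile interval containing $w$. ∎

**Lemma 13 (first sweep).** *Suppose that a window splits into at most $K$ windows inside which all queries have error $E$. Then we can build its potential tables with error $\pi=\tilde O(E+K\eta)$.*

*Proof.* Let the split be at $c=c_0<c_1<\dots$, let $b=d(V_c,\cdot)$, and fix $\Theta$. For some $\xi=\tilde O(\eta)\Theta$, we build a table on each $V_{c_j}$ with
$$\bar b(w)\le(1+\rho)b(w)+j\xi$$
whenever the right side is at most $\Theta$. For $j=1$, apply Lemma 9 to the routes of the first window.

Given the table on $V_{c_j}$, let $v\in V_{c_{j+1}}$, and let a shortest path from $V_c$ to $v$ cross $V_{c_j}$ at $w$. Lemma 12 gives a route to $v$ of price at most
$$(1+\rho)\big(b(w)+d(w,v)\big)+j\xi+\tilde O(\eta)\Theta$$
whenever this is at most $\Theta$. Lemma 9 turns these routes into the next table and adds only $\tilde O(\eta)\Theta$. The last table is the required one, and $a$ is handled symmetrically. ∎

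Accessing a route of one table needs at most one access to the previous table and $O(1)$ accesses to other routes. So an access takes $O(K)$ steps in total.

**Lemma 14 (second sweep).** *Suppose that a window $[c,c']$ splits into at most $k$ windows inside which all queries have error $E$. Suppose also that all shorter windows starting at $c$ have potential tables with error $\pi$. Then we can answer a full query for $[c,c']$ with error $\tilde O(E+k\pi)$, using $k\Lambda^{O(1)}$ queries, applications of Lemma 12 and route accesses.*

*Proof.* Let the split be at $c=c_0<c_1<\dots$. For the source gate $A$, put $f=d(A,\cdot)$ and $b=d(V_c,\cdot)$, and fix $\Theta$. On $V_{c_j}$ we keep $\Lambda^{O(1)}$ pairs $(I,\kappa)$ with $\kappa\ge0$ and $f\le b+\kappa$ on $I$. For some $\xi=\tilde O(\pi)\Theta$, each $w$ is covered by a pair with
$$b(w)+\kappa\le(1+\rho)f(w)+j\xi\tag{1}$$
whenever the right side is at most $\Theta/4$.

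Given these pairs and a gate $B\subseteq V_{c_{j+1}}$, apply Lemma 12 to each $I$, add $\kappa$, and take the minimum $\hat f(B)$. Then $\hat f(B)\ge f(B)$, and
$$\hat f(B)\le(1+\rho)f(B)+j\xi+\tilde O(\pi)\Theta\tag{2}$$
whenever the right side is at most $\Theta/4$. For $j=0$, a query in the first window gives (2). On the last post, (2) proves the lemma at scale $\Theta/8$. It remains to derive the next list of pairs from (2).

Try all multiples $\beta\in[0,\Theta/4]$ and $\theta\in[0,\Theta]$ of $\eta\Theta$, and use $\beta$-probes for $b$. A probe $p$ is *good* if $\hat f(p)$ minus a lower estimate of $b(p)$ is at most $\theta$. By Lemma 3(b), any two good probes $p\le q$ give a valid pair $([p,q],\theta)$.

A probe is *high* if its route in the potential table starts in $A^\uparrow$. Label position $i$ true if the first probe of $i^\uparrow$ is high or missing, and search as in Lemma 9. This gives a high probe $p^+$ and a non-high probe $p^-$, either of which may be missing. Each $w$ with $b(w)\le\beta$ satisfies $w\ge p^+$ or $w\le p^-$.

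If $p^+$ is good, search the positions from $p^+$ upwards. We find a position $i$ with a good probe $q\ge i$ such that the probe of position $i+1$ is bad or missing. (Position $p^+$ uses $p^+$ itself.) Add the pair $([p^+,q],\theta)$. Do the mirrored search below $p^-$.

To verify (1) for $j+1$, take $\beta$ to be $b(w)$ rounded up, and assume $w\ge p^+$ by symmetry. The minimum of the route to $p^+$ and a shortest path from $A$ to $w$ leads from $A$ to $p^+$. Their maximum leads to $w$. Thus
$$f(p)-b(p)\le f(w)-b(w)+\tilde O(\pi)\Theta$$
holds for $p=p^+$, and by Lemma 3(b) for all probes in $[p^+,w]$. These probes therefore have $f(p)\le f(w)+\tilde O(\pi)\Theta$. By (2), they are all good for some
$$\theta\le(1+\rho)f(w)-b(w)+j\xi+\tilde O(\pi)\Theta.$$
If $w>i$, the probe of position $i+1$ would be one of them, a contradiction. So $w\in[p^+,q]$. The hidden factors do not depend on $\xi$, so (1) follows for a large enough $\xi$. ∎

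### 3.5 Fast full queries

The second sweep is too slow for query time, because it calls shorter windows recursively. We use it only to precompute a structure that does not.

**Lemma 15.** *Suppose that a window has potential tables and a slow procedure for full queries, both with error $F$. Suppose that its shorter windows have been processed. With $\Lambda^{O(1)}$ slow queries and route accesses per changed edge of the block, we can build a structure that answers full queries with error $\tilde O(F)$, using $\Lambda^{O(1)}$ old queries.*

*Proof.* Let the window be $[c,c']$ and fix a scale $D$. The slow procedure and type 1 queries provide routes by Lemma 7. We need their lengths only up to a factor $4/3$, so their error does not enter the result.

For a rectangle $I\times J\subseteq V_c\times V_{c'}$, a *falling* path leads from $(\max I)^\uparrow$ to $(\min J)^\downarrow$. A *rising* path leads from $(\min I)^\downarrow$ to $(\max J)^\uparrow$. The rectangle is

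- *far* if $d(I,J)>D$;
- *clean* if no path from $I$ to $J$ of old or new length at most $2D$ contains a changed edge;
- *crossed* if it has a falling and a rising path, each of length at most $12D$.

We first cover $V_c\times V_{c'}$ by such rectangles.

*The recursion.* A node has a rectangle $I\times J$, a list of changed edges, and *fences*, which are paths across the window of length at most $2D$. A lower fence starts and ends weakly below $I$ and $J$, and an upper fence starts and ends weakly above them. Every changed edge of the window outside the list is weakly below a lower fence or weakly above an upper fence. The root has the whole rectangle, all changed edges of the window and no fences. A node with an empty list is a leaf, and empty rectangles are dropped.

At any other node, split $I$ into halves $I_1<I_2$ with $I_2\neq\emptyset$. Find the first $D$-probe $v\in J$ for $d(I_2,\cdot)$. If there is none, $I_2\times J$ is far, and we recurse on $I_1\times J$. Otherwise take a route $H$ from some $u\in I_2$ to $v$, and split the rectangle into four parts:

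1. $I_2\times J_{<v}$ is far.
2. $I_1\times J_{<v}$ is a child with the additional upper fence $H$. It keeps the listed edges below $H$.
3. $I_{>u}\times J_{\ge v}$ is a child with the additional lower fence $H$. It keeps the listed edges above $H$.
4. $I_{\le u}\times J_{\ge v}$ has the falling path $H$. It is a *marked* child and keeps the whole list.

Marked nodes, and all their descendants, use the vertically mirrored rule. Their fourth part has a rising path as well as the inherited falling one. It is therefore crossed and needs no recursion.

The depth is $O(\log n)$. Each changed edge is in $O(\log^2n)$ lists, and each vertex of $V_c$ belongs to $O(\log^2n)$ nodes.

*Leaves.* By binary search, find $u_1\in I$ with $d(u_1^\uparrow,(\min J)^\downarrow)\le12D$ such that this distance exceeds $6D$ for all later vertices of $I$. Find $v_1\in J$ in the same way for $d((\min I)^\downarrow,v_1^\uparrow)$. The lower corner $[\min I,u_1]\times[\min J,v_1]$ is crossed. It is empty if one of the searches fails. Define the upper corner symmetrically. We claim that the rest of the leaf, a union of $O(1)$ rectangles, is clean.

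If a lower fence meets an upper fence, the lower corner is the whole leaf. Otherwise, let $P$ lead from $u\in I$ to $v\in J$, have old or new length at most $2D$, and contain a changed edge. Then $P$ meets a fence, say a lower one.

Let $z$ be the first vertex of $P$ on a lower fence. Consider the stretch of $P$ that ends at $z$ and starts at the last earlier vertex on an upper fence, or at $u$ if there is none. Each of its edges has its tail strictly above all lower fences and its head strictly below all upper fences. So the stretch is unchanged.

Extending the stretch along the fences gives a path of length at most $6D$ from $u^\uparrow$ to $(\min J)^\downarrow$. Hence $u\le u_1$. The last vertex of $P$ on a lower fence shows $v\le v_1$ in the same way. Thus $(u,v)$ lies in the lower corner, which proves the claim.

*Crossed rectangles.* Put $T^-=(\min J)^\downarrow$ and $T^+=(\max J)^\uparrow$. If $u\in I$ has $a(u)\le2D$, then $d(u,T^\pm)\le14D$: take the minimum or maximum of its shortest path with the falling or rising path. Apply Lemma 5 on $I$ to $\phi=a$ and $\chi=d(\cdot,T^-)-d(\cdot,T^+)$.

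On each resulting interval $[p,q]$, Lemma 3(c) gives, for all gates $A\subseteq[p,q]$ and $B\subseteq J$,
$$d(A,B)=\min_Aa+d(p,B)-a(p)\pm\tilde O(F)D.\tag{3}$$
If $d(A,B)\le D$, then $d(p,B)\le4D$. Store an estimate of $a(p)$ and the profile of $p$ at scale $4D$. A stored profile and interval minima of $b$ estimate the distance to any $B$. So we can evaluate (3), adding a margin of $\tilde O(F)D$ to obtain an upper bound.

*Queries.* Cut $V_c$ into strips at the boundaries of all rectangles and of all intervals $[p,q]$. Store a profile at scale $D$ for each dyadic run of strips. A gate $A$ consists of $O(\log n)$ such runs and at most two partial strips. The runs are handled by their profiles.

For a partial strip, go through the $\tilde O(1)$ rectangles over it. Skip far ones. In clean ones, ask the old oracle and accept answers up to $2D$. In crossed ones, use (3), or skip the rectangle if the strip lies in none of its intervals, since then $a>D$ on it. The minimum has error $\tilde O(F)$ at scale $D$. ∎

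### 3.6 Main theorem

*Proof of Theorem 8.* In each window we build the potential tables by Lemma 13, the type 1 structures, the full query structure by Lemmas 14 and 15, and then the remaining structures of Lemma 11. Windows of length 1 inherit their queries from the level below and need only one step of Lemma 13.

*Error.* Within one block, let $E_j$ bound the errors of all tables and queries inside windows of length at most $k^j$. Take $E_0\ge K\eta$. Such a window splits into at most $k$ windows of length at most $k^{j-1}$. It also splits into at most $K$ windows of length at most $k^{\max(j-\tau,0)}$. By Lemmas 11 and 13–15, for some $\lambda=\operatorname{polylog}n$ we may take
$$E_j=\lambda\big(E_{j-1}+kE_{\max(j-\tau,0)}+kK\eta\big).$$
Induction gives $E_j\le(3\lambda)^jk^{\lceil j/\tau\rceil}E_0$. At $j=\tau^2$, one level of blocks has multiplied the error by $(\log n)^{O(\tau^2)}K$. Starting from $K\eta$, the $h$ levels give $\Gamma\eta$.

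*Query time.* Each query procedure makes $\Lambda^{O(1)}$ calls, counting all scales. A full query calls only the old oracle, once it has been passed down to the block that stores its window. By the dependencies in Lemma 11, any other query reaches full queries, old queries or a lower level after $O(1)$ nested calls. This gives $\Lambda^{O(h)}Q$. The sweeps and their routes are never run at query time.

*Construction time.* A block with $m'\ge1$ changed edges has $O(r^3)$ triples of posts, and each has $O(m')$ cells per scale. The range structures have total size $m'\Lambda^{O(1)}$ per triple. Every stored item takes $r^{O(1)}\Lambda^{O(h)}Q$ time to compute, including sweeps and route accesses. Each changed edge lies in $h$ blocks. ∎

*Proof of Theorem 1.* Take $h=L$, $\tau=L^4$ and $k=\lceil n^{1/(\tau^2h)}\rceil$. Then
$$N\le2^{L^9}n\le n^2,\qquad r\le2^{L^8}n^{1/L},\qquad \Gamma=(\log n)^{O(L^9)}n^{2/L^4}.$$
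If all weights are $\infty$, there is a trivial exact oracle. We regard it as having error $\eta_0=\varepsilon\,\Gamma^{-L-1}/\operatorname{polylog}n$. A stack of at most $L+1$ applications of Theorem 8 then has error at most $\varepsilon$. Throughout the stack,
$$\Lambda\le(\varepsilon^{-1}\log U)(\log n)^{O(L^{10})}n^{O(1/L^3)},$$
so the query time $\Lambda^{O(L^2)}$ is within the claimed bound.

Let $s=\lceil n^{1/L}\rceil$. For $i=0,\dots,L$, layer $i$ divides the updates into periods of length $s^{L-i}$. During each period it builds an oracle for the weights at the start of the period, spreading the work evenly. Layer $L$ instead builds an oracle for the current weights after every update, and answers the queries.

Layer 0 builds on the trivial oracle, with at most $n\le s^L$ changes. Layer $i\ge1$ builds on the latest finished oracle of layer $i-1$, which is $O(s^{L-i+1})$ updates old. Oracles are never modified, so these constructions do not interfere. Initially, all layers use one oracle for the input weights, built in time $O(nT)$.

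Each update costs $O(Ls)\cdot r^{O(1)}\Lambda^{O(L^2)}$ in the worst case, which is again within the claimed bound. ∎

## 4 Conclusion and open problems

Approximate distances in directed grids, and in all layered plane digraphs, can be maintained online in subpolynomial time. Three questions remain.

- Does the result extend to all planar digraphs? Our proof uses that a path crosses each column at most once, and it does not allow the embedding to change.
- Can the time be reduced to $\operatorname{poly}(\log(nU),1/\varepsilon)$? Our exponent of $1/\varepsilon$ grows with $L$.
- Can a similar structure support replacing a whole row of the DTW grid, as happens when one point of a curve moves, in time sublinear in the length of the row?

## A Deferred proofs

*Proof of Lemma 3.* (a) Take paths from $T$ to $q$ and from $T'$ to $p$. Their minimum leads from $T$ to $p$, and their maximum leads from $T'$ to $q$.

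(b) If $R$ starts in $A^\downarrow$, then $R\vee P$ leads from $A$ to $w$. The path $R\wedge P$ leads from $V$ to $p$ and has length at least $d(V,p)$. Otherwise argue in the same way with $R\wedge Q$.

(c) Assume that the right side is finite. Then some path leads from $V$ to $w$. Its median with paths from $T^\pm$ to $p$ and $q$ shows that $T^\pm$ reaches $w$. Next, take any path from $A$ to the column of $w$. Its median with paths from $T^-$ and $T^+$ to a common vertex starts in $A$. The same holds for $A'$. So all distances involved are finite.

By (a), the increments $d(A,w)-d(A,p)$ and $d(A',w)-d(A',p)$ lie between the corresponding increments for $T^+$ and $T^-$. Those differ by $\psi(w)-\psi(p)\le\psi(q)-\psi(p)$. ∎

*Proof of Lemma 4.* If the estimate for $I$ exceeds $\beta+ED$, then $\phi>\beta$ on $I$. Otherwise halve $I$ repeatedly. After $i$ steps, the current interval has minimum at most $\beta+(i+1)ED$, and $\phi>\beta$ on the part of $I$ below it.

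Move to the lower half if its estimate is at most $\beta+(i+2)ED$. If not, the minimum of the lower half exceeds $\beta+(i+1)ED$, and we move to the upper half. The invariant holds in both cases. ∎

*Proof of Lemma 5.* For the current interval, compute its first and last $D$-probes $p$ and $q$. If one is missing or $p>q$, then $\phi>D$ on the interval, and we drop it. If the computed value of $\chi(q)-\chi(p)$ is at most $4\xi$, output $[p,q]$. Otherwise recurse on both halves.

The intervals that are split at one depth are disjoint. Across each of them $\chi$ rises by more than $2\xi$, and between consecutive ones it drops by at most $\xi$. So there are $O(D/\xi)$ of them at each of the $O(\log n)$ depths. ∎
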